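\documentclass[11pt,reqno]{amsart}
\usepackage[left=33mm,right=33mm,top=30mm,bottom=32mm]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{THEalpha}{Theorem}
\renewcommand{\theTHEalpha}{\Alph{THEalpha}}
\newtheorem{CORalpha}[THEalpha]{Corollary}
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{Rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Int}{\operatorname{int}}
\def\leq{\leqslant}
\def\geq{\geqslant}

\title[The realization problem for effective Hamiltonians]{The realization problem for effective Hamiltonians and its applications}
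\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the inverse problem for the equation
\[
\tfrac12\,|c+d_xu|^2+V(x)=\overline H(c)\quad\text{in $M$},
\]
where $M$ is a closed Riemannian manifold with first Betti number $k$ and $c$ is a cohomology class. First, we show that every symmetric convex body is a sublevel set of $\overline H$, for a smooth metric and a $C^r$ potential, as soon as $\dim M\geq(60r+310)k$. Equivalently, every norm is a stable norm. Every semialgebraic body, and in particular every polytope, is obtained from $C^\infty$ data in large dimension. Second, we show that the order $rk$ is optimal for $k\geq2$, and that a generic body is not obtained from $C^\infty$ data on any closed manifold. As an application, we find smooth geodesic flows for which no nonzero cohomology class has a periodic Mather measure.
\end{abstract}

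\maketitle

\section{Introduction}

This paper concerns the cell problem of Lions, Papanicolaou and Varadhan \cite{LPV},
\begin{equation}\label{cell}
H(x,c+d_xu)=\overline H(c)\quad\text{in $M$}.
\end{equation}
Here $M$ is a closed connected manifold, and the class $c\in H^1(M;\R)$ is represented by a closed one-form. Our model is the mechanical Hamiltonian $H(x,p)=\frac12|p|^2+V(x)$. The equation has two unknowns, the viscosity solution $u$ and the constant $\overline H(c)$. As a function of $c$, the latter is called the \emph{effective Hamiltonian}, or Mather's $\alpha$-function.

For the first unknown, Chen \cite{Chen} showed that potentials give complete freedom. By adding a suitable small potential to the discounted approximation of \cite{LPV,DFIZ}, one can select any prescribed solution of \eqref{cell}. A version of this scheme for degenerate viscous equations is studied in \cite{CZ}. We ask the corresponding question for the second unknown: \emph{which shapes of the effective Hamiltonian can be produced by a potential?} The sublevel sets of $\overline H$ are dual to the unit balls of stable norms, so this is also the question of which norms are stable norms of Riemannian metrics. See \cite{BIK,BB} for the geometric problem and \cite{LTY,JTY} for its PDE form.

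We recall what is known. On the two-torus the shape is strongly constrained: for a smooth metric, the stable norm is strictly convex and is differentiable in irrational directions \cite{Bangert94}. In dimension at least three, Hedlund's example \cite{Hedlund,Bangert90} shows that the unit ball can be a polytope. Babenko and Balacheff \cite{BB} realized every symmetric polytope whose vertices have \emph{rational} directions, by making the metric small along finitely many closed curves; see also \cite{Jotz,JTY}. Irrational directions behave differently. Burago, Ivanov and Kleiner \cite{BIK} proved that the stable ball of a $C^3$ torus has no vertex in a totally irrational direction. They also gave finitely differentiable examples, in large dimension, in which it fails to be differentiable in such a direction. Massart \cite{Massart} bounded the degree of irrationality of a vertex of Mather's $\beta$-function by half the dimension of the manifold.

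These obstructions depend on the dimension of $M$. The question remains whether any obstruction survives when the dimension is large compared with the first Betti number $k$. The paper has two aims:
\begin{enumerate}
\item[\bf(I)] We show that in class $C^r$ none survives. Every norm is realized once $\dim M$ exceeds a fixed multiple of $rk$ (Theorem \ref{thmA}). In class $C^\infty$ we realize every semialgebraic norm (Theorem \ref{thmB}). Both results have versions for potentials on flat tori (Theorem \ref{thmC}).
\item[\bf(II)] We show that a dimension of order $rk$ is necessary, and that a generic norm is never the stable norm of a $C^\infty$ metric (Theorem \ref{thmD}). We also apply the construction to Mather measures (Corollary \ref{corE}).
\end{enumerate}

\section{Main results}

\subsection{Part I: Realization}

\subsubsection{Hypotheses}
Let $M$ be a closed connected smooth manifold of dimension $n$, with first Betti number $k\geq1$. A basis of the integer lattice identifies $H^1(M;\R)$ with $\R^k$. For a Riemannian metric $g$ and a potential $V<0$, we set
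\[
H(x,p)=\tfrac12|p|_g^2+V(x),\qquad \cB(g,V)=\{c\in\R^k:\overline H(c)\leq0\}.
\]
Since $\min\overline H=\max V$, every sublevel set above the minimum takes this form after a constant is added to $V$.

By a \emph{body} we mean a compact convex subset of $\R^k$, symmetric about the origin, with nonempty interior. The set $\cB(g,V)$ is a body, and its polar is the unit ball of the stable norm of the metric $-2Vg$ (Proposition \ref{jacobi}).

\subsubsection{The realization results}

\begin{THEalpha}\label{thmA}
Let $r\geq1$ be an integer, and suppose that $n\geq(60r+310)k$. For every body $\cB\subset\R^k$ there are a smooth metric $g$ and a $C^r$ potential $V<0$ on $M$ such that $\cB(g,V)=\cB$. In particular, every norm on $H_1(M;\R)$ is the stable norm of a $C^r$ Riemannian metric on $M$.
\end{THEalpha}

\begin{THEalpha}\label{thmB}
For every semialgebraic body $\cB\subset\R^k$ there is an integer $n_0$, depending only on $\cB$, with the following property. If $n\geq n_0$, then $\cB=\cB(g,V)$ for a $C^\infty$ metric $g$ and a $C^\infty$ potential $V<0$ on $M$. If $\cB$ is a polytope, one can take $n_0=370k$.
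\end{THEalpha}

No arithmetic condition is imposed in Theorem \ref{thmB}. It covers all symmetric polytopes, the $\ell^p$ balls with $p$ rational, and the unit balls of the operator and trace norms on matrices.

In the periodic setting of \cite{LPV} the metric is fixed, and only the potential may be chosen.

\begin{THEalpha}\label{thmC}
Let $\cB\subset\R^k$ be a body, let $r\geq1$, and let $n\geq(500rk)^2$. There is a $C^r$ potential $V<0$ on $\T^n=\R^n/\Z^n$ such that the effective Hamiltonian of $\frac12|p|^2+V(x)$ satisfies
\[
\{c\in\R^k:\overline H(c,0)\leq0\}=\cB .
\]
If $\cB$ is semialgebraic and $n$ is sufficiently large, $V$ can be taken $C^\infty$.
\end{THEalpha}

\subsection{Part II: Optimality and an application}

With the Hausdorff distance, the bodies in $\R^k$ form a locally compact space, hence a Baire space.

\begin{THEalpha}\label{thmD}
Let $k\geq2$.
\begin{itemize}
\item[(i)] If $n<r(k-1)/2$, then the bodies $\cB(g,V)$ with $g$ and $V$ of class $C^r$ on $M$, together with their images under $GL_k(\R)$, form a meagre set.
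\item[(ii)] There is a residual set of bodies none of which is linearly equivalent to $\cB(g,V)$ for $C^\infty$ data on any closed manifold.
\end{itemize}
\end{THEalpha}

Thus, for $k\geq2$, the least dimension in which all norms on $\R^k$ are realized in class $C^r$ lies between $r(k-1)/2$ and $(60r+310)k$.

\begin{CORalpha}\label{corE}
If $k\geq2$ and $n\geq370k$, then $M$ carries a $C^\infty$ Riemannian metric for which no nonzero cohomology class has a Mather measure supported on a closed geodesic.
\end{CORalpha}

By contrast, for a fixed class, periodicity is generic under $C^2$ perturbations by potentials \cite{DST}.

\begin{Rem}
Two questions are not settled here. We do not characterize the bodies that arise from smooth data; Theorems \ref{thmB} and \ref{thmD} only bound this class from both sides. We also do not determine the possible shapes of the whole sublevel set on $\T^n$, where $k=n$ and the obstruction of \cite{BIK} applies. The results of \cite{Chen} motivate our question but are not used in the proofs.
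\end{Rem}

\begin{Rem}[Method and its sources]
To create a vertex at a rotation vector $\omega$, we need a flow for which changing the rotation vector by $\varepsilon$ costs an action of order $\varepsilon$. For a linear flow on a torus the cost is only $\varepsilon^2$. We therefore store the phase of the rotation in digits, in such a way that the physical size of each digit is much larger than its numerical weight. This is Whitney's phenomenon \cite{Whitney}, which was brought into this subject, in finite smoothness, in \cite{BIK,Mather}.

To update the digits by a smooth flow, we use Moore's piecewise affine encoding of stack machines \cite{Moore}. The digits move like the discs of the Tower of Hanoi, so that an important digit is never deeply buried. This is in the spirit of the real-time counters of Vit\'anyi \cite{Vitanyi}. The flow is placed in $M$ by the method of thin tubes \cite{Hedlund,BB}. The use of Nash's theorem to pass to a flat metric is suggested by \cite{Tao}. Theorem \ref{thmD} follows Vitushkin's method of comparing metric entropies \cite{KT}.
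\end{Rem}

\noindent\textbf{Organization of the paper.} Section \ref{sec_machine} defines the stack machine and proves a conservation law for it. Section \ref{sec_devices} turns the machine into a piecewise affine map and estimates its pseudo-orbits. In Section \ref{sec_blocks} we suspend this map and obtain an inequality for arbitrary curves. Section \ref{sec_proofs} contains the proofs of Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}, and Section \ref{sec_opt} those of Theorem \ref{thmD} and Corollary \ref{corE}. The Appendix states the classical results that we use.

\section{A stack machine and its conservation law}\label{sec_machine}

Fix an integer $r\geq1$, and put $B=2^{3r+12}$ and $m=3r+14$. Since $2^m=4B$, we may fix a surjection
\[
\mathsf d:\{0,1\}^m\to\{0,\dots,3B-1\}\qquad\text{with }\mathsf d(0)=0 .
\]

\subsection{The machine}

There are three stacks, numbered $1,2,3$. Their entries are called \emph{discs}. There are $19$ \emph{operations}: the idle operation and, for $a,b\in\{1,2,3\}$, the following two.
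\begin{itemize}
\item $\mathsf M_{ab}$: pop a disc from stack $a$ and push it on stack $b$.
\item $\mathsf R_{ab}$: pop a disc $D$ from $a$, then pop a disc $D'$ from $b$. Let $D$ read $D'$, as defined below. Push $D'$ on $b$, then push $D$ on $a$.
\end{itemize}
An operation $\mathsf o$ involves at most two stacks. Fix a stack $\operatorname{free}(\mathsf o)$ that it does not involve.

A disc records a \emph{pointer} $\mathsf p\in\{1,2,3\}$, a \emph{counter} $\mathsf i\in\Z/3\Z$, an operation $\mathsf o$, and a word $\delta\in\{0,1\}^m$. It also has $m+1$ \emph{channels}. Channel $0$ has base $b=B$ and digit $d=\mathsf d(\delta)$. For $1\leq l\leq m$, channel $l$ has base $b=2$, and its digit $d$ is the $l$-th bit of $\delta$. In each channel the disc records a \emph{remainder} $\rho\in\{0,\dots,b-1\}$ and a \emph{carry} $\kappa\in\{0,\dots,4\}$. A disc can thus be written with
\[
m'=8+m+4m+(3r+12)+3=18r+93
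\]
bits.

When $D$ \emph{reads} $D'$, the following changes are made. Primes refer to $D'$.
\begin{enumerate}
\item[(a)] If $\mathsf i'=0$, set $\mathsf o:=\mathsf R_{\mathsf p\mathsf p'}$.

\noindent If $\mathsf i'=1$, set $\mathsf o:=\mathsf M_{\mathsf p,\operatorname{free}(\mathsf o')}$, and then $\mathsf p:=\operatorname{free}(\mathsf o')$.

\noindent If $\mathsf i'=2$, set $\mathsf o:=\mathsf o'$ if $\mathsf o'$ does not involve stack $\mathsf p$, and let $\mathsf o$ be idle otherwise.

\noindent In all cases, increase $\mathsf i'$ by one.
\item[(b)] In each channel, write $\rho'+\kappa'+d'=b\bar\kappa+\bar\rho$ with $0\leq\bar\rho<b$. Set $\kappa:=\bar\kappa$, $\rho':=\bar\rho$ and $\kappa':=0$.
\end{enumerate}
Note that $\bar\kappa\leq4$ and that the words $\delta$ never change.

One further disc $D_0$, the \emph{controller}, is kept outside the stacks. A \emph{step} has two phases. In the reading phase, a disc is popped from the stack to which $D_0$ points, is read by $D_0$, and is pushed back on the same stack. In the execution phase, the operation now recorded in $D_0$ is performed. The \emph{output} of the step in a channel is the carry written in $D_0$. We denote the output of step $t$ by $a_t$ in channel $0$, and by $a'_t\in\Z^m$ in the other channels.

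\subsection{Runs with a faulty memory}

A \emph{run} is a finite sequence of steps in which each pop is allowed to return an arbitrary disc. On each stack, pops are matched with pushes in the usual last-in first-out way. The run is \emph{$N$-reliable} on an interval $I$ of steps if the following holds. Whenever a disc is pushed and then popped during $I$, at most $3^N$ steps apart, and has fewer than $N$ discs above it at all times in between, it is popped unchanged.

\begin{Lem}\label{conservation}
Let a run be $N$-reliable on $[t_0,t_1]$, where $N\geq1$. There are words $\delta_1,\dots,\delta_N$ and, for each channel, numbers $\psi_j(t)$, defined for $0\leq j\leq N$ and $t_0+3^N\leq t\leq t_1+1$, with the following properties. Let $b$ be the base of the channel and $d_j$ the digit of $\delta_j$ in it. Then
\begin{equation}\label{psibound}
\psi_0=0,\qquad 0\leq\psi_j-\psi_{j-1}\leq5b^{1-j}.
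\end{equation}
For $t_0+3^N\leq t\leq t_1$, the output $\mathrm{out}_t$ of the channel satisfies
\begin{equation}\label{law}
\mathrm{out}_t+\psi_N(t+1)-\psi_N(t)=3\sum_{j=1}^Nd_j(3b)^{-j}+b^{-N}\hat\kappa_t,
\end{equation}
where $0\leq\hat\kappa_t\leq4$, and $\hat\kappa_t\neq0$ at most once in any $3^N$ consecutive steps. The number $\psi_j(t)$ depends only on the run, the channel, $j$ and $t$, and not on the choice of $N$, $t_0$ or $t_1$.
\end{Lem}

\begin{proof}
Let $D_1$ be the first disc popped in step $t_0$. By rule (a), at the end of the step it lies on top of the stack to which $D_0$ points. By reliability, it is the disc read in every later step of the interval, and its counter runs cyclically through $0,1,2$.

Consider three consecutive steps in which this counter is found to be $0,1,2$. Their execution phases are as follows. In the first, $D_1$ reads the top disc, other than itself, of the stack to which it points. In the second, $D_1$ moves to a stack not involved in the operation that it has just recorded. In the third, that operation is performed. So these three steps form one step of the same machine, with controller $D_1$, acting on the stacks from which $D_1$ has been deleted. Here we use that $D_0$ changes neither the pointer nor the operation of $D_1$. We call this a step of level $1$.

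Now iterate. Let $D_j$ be the disc read in the steps of level $j-1$. A step of level $j$ consists of three steps of level $j-1$ in which the counter of $D_j$ is found to be $0,1,2$. By induction, it lasts $3^j$ steps, its execution phase occurs in the last of them, and its reading phase occurs in the $3^{j-1}$-th. Hence $D_j$ is read exactly once every $3^{j-1}$ steps, and only $D_1,\dots,D_{j-1}$ can lie above it. Reliability therefore applies to $D_j$ for $j\leq N$, which justifies the induction.

The first step of level $j$ begins at most $2\cdot3^{j-1}$ steps after the first step of level $j-1$. So each of $D_1,\dots,D_N$ has been read before step $t_0+3^N$. Starting from a later step than $t_0$ yields the same discs and the same steps of each level, from the time at which they are defined.

Let $\delta_j$ be the word of $D_j$. At the beginning of step $t$, let $\rho_j$ and $\kappa_j$ be the remainder and the carry of $D_j$ as last pushed. Let $\alpha_j\in\{0,\dots,3^{j-1}-1\}$ be the number of complete steps since $D_j$ was last read. Define
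\[
\psi_j(t)=\sum_{i=1}^jb^{-i}\big(\rho_i+\kappa_i+3^{1-i}\alpha_id_i\big).
\]
Each bracket is at most $5b$, which gives \eqref{psibound}.

In one step the term $3^{1-i}\alpha_id_i$ increases by $3^{1-i}d_i$, and it decreases by $d_i$ if $D_i$ is read. In that case rule (b) transfers the amount $b^{1-i}\bar\kappa$ from the $i$-th summand to the $(i-1)$-th, or to the output if $i=1$. No carry is lost by overwriting. Indeed, for $i\geq1$ the carry of $D_i$ is written in the execution phase of a step of level $i-1$, and the reading phase of that step has set it to zero. Finally, $D_N$ receives a carry $\hat\kappa_t$ once every $3^N$ steps. Summing over $i$ gives \eqref{law}.
\end{proof}

\section{Piecewise affine devices and their pseudo-orbits}\label{sec_devices}

\subsection{Definitions}

\begin{defn}
A \emph{device} of dimension $q$ has finitely many \emph{states} and finitely many \emph{branches}. A branch $\iota$ has an initial state, a final state, a compact convex polyhedron $Q_\iota\subset\R^q$ as its domain, an orientation preserving affine bijection $F_\iota$ of $\R^q$, and an integer vector $a_\iota$ as its output. Branches with the same initial state have disjoint domains.

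Some of the coordinates, denoted by $s$ and called \emph{parameters}, are left unchanged by all the maps $F_\iota$. The device has a \emph{penalty} $\phi(s)\geq0$. On bounded sets, $\phi$ is comparable to $\dist(s,S)^p$ for some nonempty closed set $S$ and some $p\geq2$. The case $\phi=0$ is allowed.
\end{defn}

A \emph{pseudo-orbit} is a sequence $(\iota_t,z_t)_{0\leq t<T}$ such that $z_t\in Q_{\iota_t}$ and each branch starts in the final state of the preceding one. We write $a_t=a_{\iota_t}$, and $s_t$ for the parameter part of $z_t$. The \emph{errors} and the \emph{cost} of the pseudo-orbit are
\[
e_t=z_t-F_{\iota_{t-1}}(z_{t-1}),\qquad E=1+\sum_{t=1}^{T-1}|e_t|^2+\sum_{t=0}^{T-1}\phi(s_t).
\]
An \emph{ideal orbit} is a pseudo-orbit with $E=1$ in which every $z_t$ lies at distance at least $\mu$ from the complement of $Q_{\iota_t}$. Here $\mu>0$ is a small constant attached to the device.

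Suppose that a sequence $(u_t)$ is associated with each pseudo-orbit. Below, $C$ denotes constants that do not depend on the pseudo-orbit. We say that $(u_t)$ is
\begin{itemize}
\item \emph{slow} if $|u_t|\leq C$ and $\sum|u_{t+1}-u_t|\leq CE$;
\item \emph{negligible} if $u_t=\Psi_{t+1}-\Psi_t+\theta_t$, with $|\Psi_t|\leq C$ and $\sum|\theta_t|\leq CE$.
\end{itemize}
The partial sums of a negligible sequence are bounded by $CE$. A Lipschitz function of slow sequences is slow. By summation by parts, \emph{the product of a slow sequence and a negligible sequence is negligible}.

\begin{defn}
A device with outputs in $\Z^k$ \emph{realizes} a nonempty compact set $\Omega\subset\R^k$ if:
\begin{itemize}
\item[\bf(R1)] for each $\omega\in\Omega$ there are arbitrarily long ideal orbits along which the partial sums of $a_t-\omega$ are bounded by a constant $C$;
\item[\bf(R2)] along each pseudo-orbit one can choose $w_t\in\conv\Omega$ so that $a_t-w_t$ is negligible.
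\end{itemize}
\end{defn}

\subsection{The basic device}

To a sequence of words $(\delta_j)_{j\geq1}$ we associate
\[
s=3\sum_{j\geq1}6^{-j}\delta_j\in[0,\tfrac35]^m,\qquad \omega(s)=3\sum_{j\geq1}(3B)^{-j}\mathsf d(\delta_j).
\]
These points $s$ form a Cantor set $\cC$. If two sequences first differ at the index $j$, then $|s-s'|\geq6^{-j}$ and $|\omega(s)-\omega(s')|\leq3(3B)^{1-j}$. In particular $\omega$ is well defined on $\cC$. Moreover $\omega(\cC)=[0,3]$.

Extend $\omega$ to $\R^m$ by evaluating it at a chosen nearest point of $\cC$. For $s^*\in\cC$, a nearest point to $s$ lies within $2|s-s^*|$ of $s^*$. Hence
\begin{equation}\label{holder}
|\omega(s)-\omega(s^*)|\leq C|s-s^*|^{\beta}\qquad(s\in\R^m,\ s^*\in\cC),
\end{equation}
where $\beta=\log_6(3B)\geq r+1$.

\begin{Pro}\label{basic}
There is a device of dimension $60r+307$, with parameter $s\in\R^m$, zero penalty and outputs in $\{0,\dots,4\}$, such that:
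\begin{enumerate}
\item[(1)] every $s\in\cC$ is the parameter of arbitrarily long ideal orbits;
\item[(2)] $\omega(s_t)$ is slow, and $a_t-\omega(s_t)$ is negligible.
\end{enumerate}
\end{Pro}

\begin{proof}
\textbf{a) Construction.} Identify the discs with distinct points of $\{-1,1\}^{m'}$. Represent a stack by a point $y\in[-1,1]^{m'}$. Pushing $D$ is the map $y\mapsto D/2+y/4$. Its image is a cube $Q_D$, and different cubes are at distance at least $1/2$. Popping $D$ is the inverse map, defined on $Q_D$.

The coordinates of the device are the three stacks, an \emph{accumulator} $x\in[-20,20]^m$, and the parameter $s\in[-1,1]^m$. Their number is $3m'+2m=60r+307$. The states are the possible contents of the controller. A branch is a step of the machine, specified by the controller and by the discs popped. Its domain is the box of points at which these pops are successively defined; we discard branches with empty domain. Its map performs the pops and pushes of the step, and sends $x$ to $x+a'-s$. Its output is the output $a$ of channel $0$. Every pseudo-orbit thus determines a run.

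\textbf{b) Ideal orbits.} Let $s\in\cC$ have words $\delta_j$. Put on stack $1$, from the top down, infinitely many discs with words $\delta_1,\delta_2,\dots$. Let all pointers, including that of the controller, be $1$, and let all counters be $0$. Fill the other two stacks with arbitrary infinite sequences, and run the machine without faults. The first step of every level begins at time $0$, so the words in Lemma \ref{conservation} are the prescribed ones.

Given $T$, consider the $T$ steps that follow time $3^N$. If $N$ is large, \eqref{psibound} and \eqref{law} show that the partial sums of $a'_t-s$ over these steps are at most $11$ in absolute value in each coordinate. Start the accumulator at $0$. An infinite stack is represented by a point of $[-\frac23,\frac23]^{m'}$. We thus obtain an ideal orbit of length $T$, which proves (1).

\textbf{c) Quiet times.} Consider a pseudo-orbit. For $N\geq1$, call $t$ \emph{$N$-quiet} if $t\geq2\cdot6^N$ and
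\[
|e_{t'}|\leq64^{-N}\qquad\text{for }t-2\cdot6^N<t'\leq t .
\]
Let $N(t)$ be the largest such $N$, or $0$ if there is none. At most $2(6\cdot64^2)^NE$ times fail to be $N$-quiet. Since $6\cdot64^2<2^{15}\leq B$, we get
\begin{equation}\label{count}
\sum_tB^{-N(t)}\leq\sum_{N\geq1}2B^{1-N}(6\cdot64^2)^NE\leq CE .
\end{equation}

Let $t$ be $N$-quiet. We claim that the run is $N$-reliable on $[t-2\cdot6^N,t]$. Consider a disc $D$ as in the definition of reliability. The discs placed above it satisfy the same conditions and are popped earlier. By induction on the order of the pops, they are popped unchanged. So the affine maps applied to this stack between the push and the pop of $D$ cancel in pairs. Each intervening error is multiplied by at most $4^N$. At the time of the pop, the stack is therefore within $3^N4^N64^{-N}<1/2$ of $Q_D$, and the disc popped is $D$. This proves the claim.

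Let $\delta_1,\dots,\delta_N$ be the words given by Lemma \ref{conservation}, and put $s^*=3\sum_{j\leq N}6^{-j}\delta_j\in\cC$. Sum \eqref{law}, for the channels of base $2$, over $J=[t-6^N,t)$. At most $2^N$ of the carries $\hat\kappa_{t'}$ are nonzero, so
\[
\sum_{t'\in J}a'_{t'}=6^Ns^*+O(1).
\]
The accumulator is bounded, so $\sum_{t'\in J}(a'_{t'}-s_{t'})=O(1)$. Moreover $|s_{t'}-s_t|\leq6^N64^{-N}\leq6^{-N}$ for $t'\in J$. It follows that $s_t$ and $s_{t-1}$ are within $C6^{-N}$ of $s^*$. By \eqref{holder},
\begin{equation}\label{close}
|\omega(s_t)-\omega(s^*)|+|\omega(s_{t-1})-\omega(s^*)|\leq CB^{-N}.
\end{equation}

\textbf{d) Conclusion.} By \eqref{close}, $|\omega(s_t)-\omega(s_{t-1})|\leq CB^{-N(t)}$. This is trivially true when $N(t)=0$. By \eqref{count}, $\omega(s_t)$ is slow.

In channel $0$, put $\Psi_t=\psi_{N(t)}(t)$, with the conventions $\psi_0=0$ and $N(T)=0$. By \eqref{psibound}, $\Psi_t$ is bounded and
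\[
|\psi_{N(t)}(t+1)-\Psi_{t+1}|\leq C\big(B^{-N(t)}+B^{-N(t+1)}\big).
\]
The sum on the right of \eqref{law} equals $\omega(s^*)$. Hence \eqref{law} and \eqref{close} give
\[
|a_t-\omega(s_t)+\Psi_{t+1}-\Psi_t|\leq C\big(B^{-N(t)}+B^{-N(t+1)}\big).
\]
Together with \eqref{count}, this proves (2).
\end{proof}

\subsection{Realization of compact sets}

\begin{Pro}\label{compact}
Every nonempty compact set $\Omega\subset[-1,1]^k$ is realized by a device of dimension $(60r+307)k$ with a $C^r$ penalty. If $\Omega$ is a point, the penalty can be taken smooth.
\end{Pro}

\begin{proof}
Run $k$ basic devices in parallel, and subtract $1$ from each output. For $s=(s^1,\dots,s^k)$ put $w(s)=(\omega(s^l)-1)_{l\leq k}$. By Proposition \ref{basic}, $a_t-w(s_t)$ is negligible.

Let $S=\{s\in\cC^k:w(s)\in\Omega\}$. This set is compact, and $w(S)=\Omega$. Let $\phi$ be a $C^r$ function comparable to $\dist(\cdot,S)^{r+1}$ (Proposition \ref{stein}). If $w_t$ is a nearest point of $\Omega$ to $w(s_t)$, then $|w_t-w(s_t)|\leq C\phi(s_t)$ by \eqref{holder}. This proves {\bf(R2)}. Property {\bf(R1)} follows from Proposition \ref{basic}, since $E=1$ on ideal orbits.

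If $\Omega$ is a point, choose $s^*\in S$ and take $\phi(s)=|s-s^*|^2$ instead.
\end{proof}

For semialgebraic sets, the device can check the defining equations by itself. It multiplies rates by letting one machine set the speed of another.

\begin{Pro}\label{algebraic}
Every nonempty compact semialgebraic set in $[-1,1]^k$ is a finite union of sets that are realized by devices with smooth penalties.
\end{Pro}

\begin{proof}
By Proposition \ref{hironaka}, it suffices to realize a set $\Omega\subset[-1,1]^k$ that is the image of a compact nonsingular real algebraic set $Y\subset\R^q$ under the projection $\operatorname{pr}$ to the first $k$ coordinates. Translating $\Omega$ by an integer vector only shifts the outputs. After such a translation, and an affine change of the other coordinates, we may assume $Y\subset[1,4]^q$. Let $P=(P_1,\dots,P_J)$ generate the ideal of $Y$. We scale $P$ so that its coefficients lie in $[-1,1]$.

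\textbf{a) Variables.} We use the basic device with $r=1$. To each coordinate $X_l$ attach a parameter $s^l\in\R^m$, and put $X_l(s)=1+\omega(s^l)$. Write $X=(X_1,\dots,X_q)$.

For each coefficient of $P$ introduce one more variable $X_l$, $l>q$, with its own parameter $s^l$. Choose $s^l_*\in\cC$ so that the coefficient equals $X_l-2$ when $s^l=s^l_*$. Substituting $X_l-2$ for the coefficients gives a polynomial map $\widetilde P$ with integer coefficients. Take the penalty
\[
\phi(s)=\sum_{l>q}|s^l-s^l_*|^2 .
\]
Regarding $\widetilde P$ as a function of $s$, we have $|\widetilde P(s)-P(X(s))|\leq C\phi(s)$ by \eqref{holder}.

\textbf{b) Monomials.} Run one basic device for each parameter. Then all the sequences $X_l(s_t)$ are slow. We claim that, for every monomial $W$ in the variables, the device can be enlarged to produce integers $b_t\geq1$ such that $b_t-W(s_t)$ is negligible.

For $W=1$ take $b_t=1$. Suppose that the claim holds for $W$. Add a new copy of the basic device, with its own stacks and accumulator but with the parameter $s^l$. Let it make $b_t$ steps during step $t$, and let $b'_t$ be the sum of $1+a$ over these steps, where $a$ is its output. Since $b_t$ is bounded, the result is again a device. Its branches are compositions of branches, and their domains are the sets on which these compositions are defined.

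Since $1\leq b_t\leq C$, a pseudo-orbit of cost $E$ induces a pseudo-orbit of the new copy of cost at most $CE$. Grouping its steps, we see from Proposition \ref{basic} that $b'_t-b_tX_l(s_t)$ is negligible. So is $(b_t-W(s_t))X_l(s_t)$, as the product of a negligible and a slow sequence. This proves the claim for $WX_l$. Whenever all $s^l$ lie in $\cC$ and $\phi(s)=0$, we still have arbitrarily long ideal orbits with parameter $s$, obtained by running every copy along an ideal orbit.

\textbf{c) Equations.} Taking integer combinations, we obtain outputs $p_t\in\Z^J$ such that $p_t-P(X(s_t))$ is negligible. On ideal orbits with $X(s)\in Y$, the partial sums of $p_t$ are therefore bounded by some integer $A$.

Add to the state a vector in $\{-A,\dots,A\}^J$ that is increased by $p_t$ at step $t$, and delete the branches that would take it out of this range. The ideal orbits with $X(s)\in Y$ survive if the vector starts at $0$. Along every pseudo-orbit, $p_t$ is now the increment of a bounded sequence. Hence $P(X(s_t))$ is negligible.

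\textbf{d) Conclusion.} There is a smooth map $G:\R^q\to\conv\Omega$ that equals $\operatorname{pr}$ on $Y$. Indeed, compose $\operatorname{pr}$ with the nearest point projection near $Y$, and interpolate with a fixed point of $\Omega$ by a cutoff.

The zero set of $P$ is $Y$, and $dP$ has rank $\operatorname{codim}Y$ along $Y$. By Hadamard's lemma and a partition of unity, $\operatorname{pr}-G=\Gamma P$ for a smooth matrix valued function $\Gamma$. Since $\Gamma(X(s_t))$ is slow, the sequence $\operatorname{pr}X(s_t)-G(X(s_t))$ is negligible.

As the output $a_t$ of the device, take the integers $b_t$ attached to the monomials $X_1,\dots,X_k$. Then {\bf(R2)} holds with $w_t=G(X(s_t))$. Every point of $Y$ has the form $X(s)$ with all $s^l\in\cC$ and $\phi(s)=0$, so {\bf(R1)} holds as well.
\end{proof}

\section{From pseudo-orbits to curves}\label{sec_blocks}

We write $h_\Omega(c)=\max_{\omega\in\Omega}c\cdot\omega$. All curves are absolutely continuous.

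\begin{defn}
A \emph{block} for $\Omega$ with constant $\varkappa$ is a compact region $U$ in a smooth manifold, with the following objects defined near $U$: a smooth Riemannian metric, a smooth closed one-form $\tau$ of norm one, a smooth closed $\R^k$-valued one-form $\eta$ with integer periods, and a function $f\geq0$. We require, for some constant $C$:
\begin{itemize}
\item[\bf(B1)] There is a compact set $Z\subset\Int U\cap\{f=0\}$ that contains, for each $\omega\in\Omega$, arbitrarily long curves $\gamma:[0,T]\to Z$ with
\[
|\dot\gamma|=\tau(\dot\gamma)=1,\qquad\Big|\int_\gamma\eta-T\omega\Big|\leq C .
\]
\item[\bf(B2)] For every curve $\gamma$ in $U$ and every unit vector $c\in\R^k$,
\[
\int_\gamma\big(c\cdot\eta-h_\Omega(c)\tau\big)\leq C+\varkappa\int\big(|\dot\gamma|-\tau(\dot\gamma)+f|\dot\gamma|\big).
\]
\end{itemize}
\end{defn}

\subsection{Suspension of a device}

\begin{Pro}\label{suspension}
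Let $\varepsilon>0$. Suppose that $\Omega$ has diameter at most $\varepsilon$ and is realized by a device of dimension at most $n-2$. Then $\Omega$ has an $n$-dimensional block with constant $216\varepsilon$, whose function $f$ is as regular as the penalty. The region $U$ is an orientable union of finitely many $0$-handles and $1$-handles.
\end{Pro}

\begin{proof}
\textbf{a) Construction.} Fix $v\in\Omega$ and a large integer $L$. Form a new device whose branches are the compositions of $L$ consecutive branches that occur along the ideal orbits of {\bf(R1)}. The output of such a composition is the sum of the $L$ outputs. For large $L$ it satisfies
\[
|a_\iota-Lv|\leq\varepsilon L+C\leq2\varepsilon L .
\]
A pseudo-orbit of the new device of length $T$ expands to one of the old device of length $LT$. So {\bf(R2)} gives, for every unit vector $c$,
\begin{equation}\label{discrete}
\sum_{t<T}\big(c\cdot a_t-Lh_\Omega(c)\big)\leq C_0\Big(1+\sum|e_t|^2+L\sum\phi(s_t)\Big),
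\end{equation}
with $C_0$ independent of $L$. Fix $L$ so large that also $C_0\leq\varepsilon L$.

Add a coordinate in $[-1,1]$, which the branches map affinely and increasingly onto pairwise disjoint subintervals of $[-\frac12,\frac12]$. The sets $F_\iota(Q_\iota)$ are then pairwise disjoint. Add further coordinates in $[-1,1]$, on which the branches act trivially, to reach dimension $n-1$. Inequality \eqref{discrete} and the ideal orbits persist. Let $\mathbf Q$ be a cube whose interior contains all the sets $Q_\iota$ and $F_\iota(Q_\iota)$.

Take a box $\mathbf Q\times[0,\frac12]$ for each state, and a tube $Q_\iota\times[\frac12,1]$ for each branch. Attach the bottom of the tube to the top of the box of its initial state by the identity. Attach its top to the bottom of the box of its final state by $(z,1)\sim(F_\iota z,0)$. The result is $U$. The same gluing with slightly larger open pieces gives a smooth manifold containing $U$. It is orientable because the maps $F_\iota$ preserve orientation.

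Let $\vartheta\in\R/\Z$ be the last coordinate. The coordinate $z$ of a box extends to the tubes attached to it so as to be constant along $\partial_\vartheta$. (If a tube has both ends on the same box, we read this in the cover on which $\vartheta$ is real valued.) Choose a smooth metric in which $\partial_\vartheta$ has norm one and is orthogonal to $\ker d\vartheta$, and in which
\[
|w|\geq\Lambda|dz(w)|\qquad\text{for }w\in\ker d\vartheta
\]
in each of these finitely many coordinate systems. The constant $\Lambda$ will be chosen below.

Let $\chi$ be a smooth function supported in $(\frac34,1)$, with $0\leq\chi\leq5$ and integral one. Put $\eta=Lv\,d\vartheta$ on the boxes, and
\[
\eta=\big(Lv+(a_\iota-Lv)\chi(\vartheta)\big)\,d\vartheta
\]
on the tube of $\iota$. This form is closed, and its periods are integer combinations of the vectors $a_\iota$. For a unit vector $c$, the form $\xi=c\cdot\eta-Lh_\Omega(c)\,d\vartheta$ has norm at most $11\varepsilon L$.

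\textbf{b) The estimate.} Let $\gamma$ be a unit speed curve in $U$, and let $\mathcal D=\int(1-\dot\vartheta)$. Cut $\gamma$ into at most $1+8\mathcal D$ arcs, on each of which $\int(1-\dot\vartheta)\leq\frac18$.

Consider one arc, and lift $\vartheta$ to $\R$ along it. For $\sigma<\sigma'$ we have
\[
\vartheta(\sigma')-\vartheta(\sigma)\geq\sigma'-\sigma-\tfrac18 .
\]
Let $\sigma_0<\dots<\sigma_T$ be the first times at which $\vartheta$ reaches the successive points of $\frac34+\Z$ above its initial value. Then $1\leq\sigma_{t+1}-\sigma_t\leq\frac98$. The part of the arc outside $[\sigma_0,\sigma_T]$ has length at most $\frac94$, and so does the whole arc if there are no such times.

At time $\sigma_t$ the curve is at a point $(z_t,\frac34)$ of the tube of some branch $\iota_t$. It cannot go back by more than $\frac18$ in $\vartheta$. Until time $\sigma_{t+1}$ it therefore stays in the final box of $\iota_t$ and the tubes attached to that box. Hence $(\iota_t,z_t)$ is a pseudo-orbit, and the integral of $\eta$ over $[\sigma_t,\sigma_{t+1}]$ is $a_{\iota_t}$.

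Put $\mathcal D_t=\int_{\sigma_t}^{\sigma_{t+1}}(1-\dot\vartheta)$. The component of $\dot\gamma$ in $\ker d\vartheta$ has squared norm $1-\dot\vartheta^2\leq2(1-\dot\vartheta)$. By the Cauchy--Schwarz inequality, both $|e_{t+1}|$ and the oscillation of $s$ on $[\sigma_t,\sigma_{t+1}]$ are at most $2\Lambda^{-1}\mathcal D_t^{1/2}$. Since $\phi$ is comparable to $\dist(\cdot,S)^p$ with $p\geq2$, it follows that
\[
\phi(s_t)\leq C\int_{\sigma_t}^{\sigma_{t+1}}\phi+C\Lambda^{-2}\mathcal D_t .
\]
Now \eqref{discrete} yields
\[
\int_{\gamma|[\sigma_0,\sigma_T]}\xi\leq\varepsilon L+C_1\Lambda^{-2}+C_1\int_{\sigma_0}^{\sigma_T}\phi,
\]
with $C_1>0$ independent of $\Lambda$. Choose $\Lambda$ with $C_1\Lambda^{-2}\leq\varepsilon L$. The integral of $\xi$ over the whole arc is then at most $27\varepsilon L+C_1\int\phi$. Summing over the arcs,
\[
\int_\gamma\xi\leq27\varepsilon L+216\,\varepsilon L\,\mathcal D+C_1\int\phi .
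\]

Multiply the metric by $L^2$, put $\tau=L\,d\vartheta$, and let $f$ be a sufficiently large multiple of $\phi(s)$. The last inequality gives {\bf(B2)}. The ideal orbits of {\bf(R1)} give integral curves of $\partial_\vartheta$ in a compact subset of $\Int U\cap\{f=0\}$, which proves {\bf(B1)}.
\end{proof}

\subsection{Gluing the blocks}

\begin{Pro}\label{gluing}
Let $\Omega_1,\dots,\Omega_I$ be compact sets such that
\[
\cB=\{c\in\R^k:h_{\Omega_i}(c)\leq1\text{ for all }i\}
\]
is a body contained in the ball of radius $R$. Let $\zeta$ be a smooth closed $\R^k$-valued one-form on a smooth closed connected Riemannian manifold $(M,g)$. Suppose that $M$ contains disjoint blocks $U_i$ for the sets $\Omega_i$, of the same dimension as $M$, with metric $g$ and constant $\varkappa<1/(2R)$. Suppose also that $\zeta-\eta$ is exact on each $U_i$.

Then there is a function $A\geq1$ on $M$, as regular as the functions $f$ of the blocks, such that $c\in\cB$ if and only if
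\begin{equation}\label{calib}
\int_\gamma c\cdot\zeta\leq\int A(\gamma)\,|\dot\gamma|\qquad\text{for every closed curve $\gamma$ in $M$}.
\end{equation}
\end{Pro}

\begin{proof}
Extend the functions $f$ to a nonnegative function on $M$ of the same regularity. Choose a smooth function $\varrho:M\to[0,1]$ that vanishes on the sets $Z$ of {\bf(B1)} and equals one outside the interiors of the blocks. We take $A=1+f+K\varrho$ with $K$ large.

Let $c\in\cB$. We first show that every curve in $U_i$ satisfies
\begin{equation}\label{inside}
\int_\gamma c\cdot\zeta\leq C+\int(1+f)|\dot\gamma| .
\end{equation}
Since $h_{\Omega_i}(c)+h_{\Omega_i}(-c)\geq0$, we may assume that $h=h_{\Omega_i}(c)\in[0,1]$, after replacing $c$ by $-c$ and reversing $\gamma$ if necessary. For every tangent vector $v$,
\begin{equation}\label{affine}
h\,\tau(v)+\varkappa R\big(|v|-\tau(v)\big)\leq|v| .
\end{equation}
Indeed, the left side is affine in $\tau(v)\in[-|v|,|v|]$, and the inequality holds at both endpoints. For $v\neq0$ it is strict unless $\tau(v)=|v|$. Combining \eqref{affine} with {\bf(B2)} gives \eqref{inside}.

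Now let $\gamma$ be closed. If it lies in one block, apply \eqref{inside} to its iterates to obtain \eqref{calib}. Otherwise, consider the maximal arcs of $\gamma$ that lie in the interior of a block and meet $\{\varrho\leq\frac12\}$. On each of them,
\[
\int\varrho|\dot\gamma|\geq\tfrac12\dist\big(\{\varrho\leq\tfrac12\},\{\varrho=1\}\big)>0 .
\]
So they are finite in number, and for large $K$ the term $K\varrho$ absorbs the constant in \eqref{inside} on each. On the rest of $\gamma$ we have $A\geq K/2\geq|c\cdot\zeta|$. Thus \eqref{calib} holds, for a value of $K$ that depends neither on $c\in\cB$ nor on $\gamma$.

If $c\notin\cB$, then $c\cdot\omega>1$ for some $\omega$ in some $\Omega_i$. Close up the curves of {\bf(B1)} by arcs of bounded length. The two sides of \eqref{calib} are then $T\,c\cdot\omega+O(1)$ and $T+O(1)$. So \eqref{calib} fails for large $T$.
\end{proof}

\section{Proof of the realization results}\label{sec_proofs}

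Replacing $V$ by $\mu^2V$ multiplies the sublevel set by $\mu$. It is therefore enough to realize $\cB$ up to a dilation, and we may assume that its polar $\cB^\circ$ lies in $[-1,1]^k$. Let $\cB$ be contained in the ball of radius $R$, and put $\varepsilon=1/(1000R)$.

We choose compact sets $\Omega_1,\dots,\Omega_I$ of diameter at most $\varepsilon$, whose union has convex hull $\cB^\circ$, and devices that realize them.
\begin{itemize}
\item In general, intersect $\cB^\circ$ with small closed cubes and apply Proposition \ref{compact}. The devices have dimension $(60r+307)k$ and $C^r$ penalties.
\item If $\cB$ is a polytope, take the vertices of $\cB^\circ$ and apply Proposition \ref{compact} with $r=1$. The devices have dimension $367k$ and smooth penalties.
\item If $\cB$ is semialgebraic, so is $\cB^\circ$. Apply Proposition \ref{algebraic} to its intersections with small closed cubes. The devices have smooth penalties, and their dimensions depend only on $\cB$.
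\end{itemize}

\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmB}]
In each case the devices have dimension at most $n-2$. Proposition \ref{suspension} gives $n$-dimensional blocks $U_i$ with constant $216\varepsilon<1/(2R)$.

Let $\gamma_1,\dots,\gamma_k$ be based loops whose homology classes are dual to our basis of $H^1(M;\R)$. Their squares preserve orientation. Choose a smooth closed form $\zeta=(\zeta_1,\dots,\zeta_k)$ with $\int_{\gamma_j^2}\zeta_l=\delta_{jl}$.

Embed the $0$-handles of all the blocks disjointly, preserving orientation, in a coordinate ball around the base point. For a branch with output $a=(a^1,\dots,a^k)$, let the core of its tube follow the loop $\gamma_1^{2a^1}\cdots\gamma_k^{2a^k}$. Since $n\geq3$, these cores can be taken embedded, pairwise disjoint, and disjoint from the $0$-handles except at their ends. They follow orientation preserving loops, so the tubular neighborhood theorem extends the embedding to the tubes.

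The forms $\zeta$ and $\eta$ have the same periods on each $U_i$. Extend the metrics of the blocks to a smooth metric $g$ on $M$. Let $A$ be given by Proposition \ref{gluing}, and put $V=-A^2/2$. The class of $c\cdot\zeta$ has coordinates $c/2$. By Proposition \ref{jacobi}, $\cB(g,V)=\frac12\cB$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Take blocks with constant $\varkappa=216\varepsilon$ and dimension $q=(60r+310)k$. In the smooth semialgebraic case, take $q$ large enough for the devices above. Write $U$ for one of the blocks and $g_U$ for its metric.

\textbf{a) Embedding.} Since $\eta$ has integer periods, there is a smooth map $\Theta$ from a neighborhood of $U$ to $\T^k$ with $d\Theta=\eta$. For a large $\mu$, the same for all blocks, $\mu^2g_U-\Theta^*dx^2$ is a Riemannian metric near $U$.

Extend this metric to a closed manifold containing $U$. By Nash's theorem (Proposition \ref{nash}), it is induced by a smooth embedding $\Phi$ into a small ball of $\T^{n-k}$. This requires $n\geq k+q(3q+11)/2$, which holds for $q\leq370rk$ and $n\geq(500rk)^2$. We use disjoint balls for different blocks. The map $(\Theta,\Phi)$ embeds $U$ in $\T^n$, and the flat metric induces $\mu^2g_U$ on it.

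\textbf{b) Thickening.} Let $U'$ be a thin normal disc bundle over $U$ in $\T^n$, with projection $\pi$. Let $\nu$ be the length of the normal vector. Put $\tau'=\pi^*\tau$ and $\eta'=\pi^*\eta$. Give $U'$ the conformally flat metric $|\cdot|'$ in which $\tau'$ has norm one. It induces $g_U$ on $U$.

Let $X$ and $X'$ be the unit vector fields dual to $\tau$ and $\tau'$. Write a tangent vector as $v=\tau'(v)X'+w$, with $w\in\ker\tau'$. The vectors $d\pi(X')-X$ and $d\pi(w)$ lie in $\ker\tau$. The first has norm $O(\nu)$, and the second has norm at most $(1+O(\nu))|w|'$. So if $U'$ is thin enough, there is a constant $K'$ such that
\[
|d\pi(v)|^2\leq|v|'^{\,2}+|w|'^{\,2}+K'\nu^2|v|'^{\,2},\qquad |d\pi(v)|\leq2|v|' .
\]
Since $|w|'^{\,2}\leq2|v|'\big(|v|'-\tau'(v)\big)$, we deduce that
\[
|d\pi(v)|-\tau'(v)\leq2\big(|v|'-\tau'(v)\big)+K'\nu^2|v|' .
\]
Apply {\bf(B2)} to $\pi\circ\gamma$. We find that $U'$ is a block with constant $2\varkappa<1/(2R)$ and function $f\circ\pi+K'\nu^2$.

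\textbf{c) Conclusion.} Extend the metrics of the blocks $U'$ to a smooth metric $A_0^2\,dx^2$ on $\T^n$. Proposition \ref{gluing} applies with $\zeta=(dx_1,\dots,dx_k)$. By Proposition \ref{jacobi}, the potential $V=-(AA_0)^2/2$ has the required property.
\end{proof}

\section{Optimality and Mather measures}\label{sec_opt}

\subsection{Proof of Theorem \ref{thmD}}

\textbf{(i)} Fix a smooth metric $g_*$ on $M$. For an integer $j\geq1$, let $\mathcal G_j$ be the set of $C^r$ metrics $g\geq g_*/j$ with $\|g\|_{C^r}\leq j$. Let $\mathcal F_j$ be the set of bodies
\[
\Gamma\,\cB(g,-\tfrac12),\qquad g\in\mathcal G_j,\quad\Gamma\in GL_k(\R),\quad\|\Gamma^{\pm1}\|\leq j .
\]
By Proposition \ref{jacobi}, it suffices to show that each $\mathcal F_j$ is nowhere dense.

If two metrics in $\mathcal G_j$ are $\varepsilon$-close in $C^0$, their lengths agree up to a factor $1+C\varepsilon$. The same is then true of their bodies, which are uniformly bounded. By Proposition \ref{entropy}, $\mathcal F_j$ and its closure can therefore be covered by $\exp(C\varepsilon^{-n/r})$ balls of radius $\varepsilon/3$.

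On the other hand, every nonempty open set of bodies contains a smooth body with positive curvature. As in \cite{Dudley}, choose on it $N\geq C^{-1}\varepsilon^{-(k-1)/2}$ pairs of opposite caps of height $\varepsilon$, all disjoint. Removing an arbitrary subfamily of these pairs gives $2^N$ bodies at mutual distance at least $\varepsilon$. For small $\varepsilon$, they all lie in the given open set. Since $n/r<(k-1)/2$, this set is not contained in the closure of $\mathcal F_j$.

\textbf{(ii)} There are countably many closed manifolds up to diffeomorphism. Apply (i), with $r$ large, to each of those with first Betti number $k$. \qed

\subsection{Proof of Corollary \ref{corE}}

Choose a polytope $\cB$ such that no vertex of $\cB^\circ$ is proportional to an integer vector. Perform the construction of Theorem \ref{thmB}, in which each $\Omega_i$ is a single vertex. In Proposition \ref{gluing}, take $K$ twice as large as necessary. We consider the smooth metric $A^2g$.

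Suppose that a nonzero class has a Mather measure supported on a closed geodesic $\gamma$. After the class is rescaled, $\gamma$ gives equality in \eqref{calib} for some $c\in\partial\cB$. Since \eqref{calib} remains true when $K$ is halved, $\varrho$ vanishes on $\gamma$. So $\gamma$ lies in the block of some vertex $\omega$.

As in the proof of \eqref{inside}, we may assume that $c\cdot\omega\geq0$. For a closed curve, {\bf(B2)} holds with $C=0$, by iteration. Since $\varkappa R<\frac12$, equality in \eqref{calib} and the strictness in \eqref{affine} force
\[
f=0,\qquad\tau(\dot\gamma)=|\dot\gamma|\qquad\text{along }\gamma .
\]
Applying {\bf(B2)} in every direction now gives $\int_\gamma\eta=\omega\int_\gamma\tau$. The left side is an integer vector, and $\int_\gamma\tau>0$. This contradicts the choice of $\cB$. \qed

\appendix
\section{Classical results used in the paper}

For $H=\frac12|p|_g^2+V$, the Lagrangian is $L=\frac12|v|_g^2-V$. Let $\zeta_c$ be a closed form in the class $c$. By the characterization of the critical value in \cite{CIPP,Fathi}, $\overline H(c)\leq0$ if and only if $L-\zeta_c$ has nonnegative action on all closed curves. Optimizing over the parametrization gives the following.

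\begin{Pro}\label{jacobi}
If $V<0$, then $\overline H(c)\leq0$ if and only if
\[
\int_\gamma\zeta_c\leq\int\sqrt{-2V(\gamma)}\,|\dot\gamma|_g\qquad\text{for every closed curve }\gamma .
\]
Equivalently, $c$ lies in the polar of the unit ball of the stable norm of $-2Vg$.
\end{Pro}

A Mather measure of class $c$ is a closed probability measure on $TM$ that minimizes $\int(L-\zeta_c)$. For a geodesic flow, suppose that such a measure is carried by a closed geodesic and that $c$ has dual stable norm one. Then the integral of $\zeta_c$ over this geodesic equals its length.

The next statement follows by raising the regularized distance of \cite[Chapter VI, Theorem 2]{Stein} to the power $r+1$.

\begin{Pro}\label{stein}
For every nonempty closed set $S\subset\R^q$ and every integer $r\geq1$, there is a $C^r$ function on $\R^q$ comparable to $\dist(\cdot,S)^{r+1}$.
\end{Pro}

\begin{Pro}\label{hironaka}
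Every compact semialgebraic subset of $\R^k$ is a finite union of coordinate projections of compact nonsingular real algebraic sets.
\end{Pro}

Indeed, by \cite[Theorem 2.7.2]{BCR} the set is a finite union of sets $\{P_1\geq0,\dots,P_J\geq0\}$. Each of these is the projection of the compact algebraic set $\{P_j(x)=y_j^2,\ j\leq J\}$. Apply resolution of singularities \cite{Hironaka} to the irreducible components of this set, and inductively to their singular loci. Finally, replace the resolving maps by their graphs.

\begin{Pro}[\cite{Nash}]\label{nash}
A closed $C^\infty$ Riemannian manifold of dimension $q$ has a $C^\infty$ isometric embedding into any ball of $\R^{q(3q+11)/2}$.
\end{Pro}

\begin{Pro}[\cite{KT}]\label{entropy}
On a closed $n$-manifold, a bounded set of $C^r$ sections of a vector bundle can be covered by $\exp(C\varepsilon^{-n/r})$ balls of radius $\varepsilon$ in the $C^0$ norm, for $0<\varepsilon<1$.
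\end{Pro}

\end{document}
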